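\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{de}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
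\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\fgt}{fgt}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{$K$-theory of Hilbert Spaces and Arakelov Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using coextensions of hermitian forms and the geometric realization spectral sequence, we compute the stable homology of the compact groups $O(n)$, $U(n)$ and $Sp(n)$ made discrete, in all degrees, in terms of the algebraic $K$-theory of $\R$, $\C$ and $\HH$. As an application, we compute the $K$-theory of Arakelov bundles over a number ring.
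\end{abstract}
\maketitle

{\hypersetup{hidelinks}\tableofcontents}

\section{Introduction}
A Lie group can be stripped of its topology, and the homology of the resulting abstract group governs the characteristic classes of flat bundles. Determining this homology is an old problem, see \cite{Mil83} and \cite{Sah86}. The compact groups are of particular interest because of scissors congruence. For instance, the kernel of the Dehn invariant for spherical polyhedra in dimension three is described by $H_3(SU(2))$, see \cite{Dup01}.

\medskip

Algebraic $K$-theory organizes the stable part of such homology groups. Let $D$ be one of $\R$, $\C$ and $\HH$, and let $U_n(D)$ be the group $O(n)$, $U(n)$ or $Sp(n)$, respectively, with the discrete topology. Finite-dimensional Hilbert spaces over $D$ and their isometries give rise to a spectrum $K^u(D)$, and each component of its infinite loop space has the homology of $U(D)=\bigcup_n U_n(D)$. Forgetting the inner product gives a map $K^u(D)\to K(D)$ to Quillen's $K$-theory. Note that $K^u(D)$ is not Karoubi's hermitian $K$-theory $\GW(D)$. The latter is built from the indefinite groups, and its theory relies on hyperbolic forms, which are not available among Hilbert spaces.

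\medskip

So far, the relation between $K^u(D)$ and $K(D)$ has been understood in low degrees. Sah \cite{Sah86} proved homological stability for the groups $U_n(D)$ and expressed their Schur multipliers through $K_2(\C)$. Degree three was studied by Dupont, Parry and Sah in \cite{DPS88} and \cite{Sah89}, and by B\"okstedt, Brun and Dupont \cite{BBD98}, who proved Sah's conjecture that $O(n)$ and the isometry group of hyperbolic $n$-space have the same homology in degrees below $n$. With finite coefficients, $K(D)$ and $\GW(D)$ are known by work of Suslin \cite{Sus84} and Karoubi \cite{Kar84}, but this says nothing about the rational homology. We know of no computation of the homology of $U(D)$ beyond degree three. Our main result covers all degrees. Let $T$ be the involution of $K_n(D)$ induced by $g\mapsto (g^*)^{-1}$, and put $K_n(D)^+=\ker(1-T)$ and $K_n(D)^-=\im(1-T)$.
\begin{theorem*}[Theorem \ref{main} and Corollary \ref{homology}]
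The map $K^u(D)\to K(D)$ is the inclusion of a wedge summand with homotopy groups $K_n(D)^+$. The complementary summand is rational and has homotopy groups $K_n(D)^-$. In particular, $H_*(U(D);\Z)\to H_*(\GL(D);\Z)$ is split injective, and $H_*(U(D);\Q)$ is the free graded-commutative algebra on $\bigoplus_{n\geq 1}K_n(D)^+\otimes\Q$.
\end{theorem*}
By Sah's stability theorem, this determines $H_i(U_n(D))$ for all $i<n$. The answer is given in terms of $K_*(D)$, whose uniquely divisible part is itself not known explicitly, and we make no claim outside the stable range.

\medskip

Hilbert spaces are the data at infinity in Arakelov geometry. Dyckerhoff and Kapranov \cite[Section 2.4]{DK19} observed that lattices with a metric form a proto-exact category, so that they have higher $K$-groups. To our knowledge, these have not been computed before. For a number field $F$ with ring of integers $\cO_F$, we denote the $K$-groups of Arakelov bundles by $K_n(\overline{\cO}_F)$.
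\begin{theorem*}[Theorem \ref{arakelov}]
For all $n\geq 1$, there is an isomorphism
$$K_n(\overline{\cO}_F)\cong K_n(\cO_F)_{\mathrm{tors}}\oplus\coker\Bigl(K_{n+1}(\cO_F)\to\bigoplus_{v\mid\infty}K_{n+1}(F_v)^-\Bigr).$$
\end{theorem*}

Our method comes from Wittich's computation of $K_1$ of matroids \cite{Wit26}. There, a matroid $M$ is enlarged to its free coextension, which has $M$ as a contraction and a freer matroid as a restriction. The construction respects automorphisms, so $M$ can be exchanged for the freer matroid without changing any class in the geometric realization spectral sequence. We apply this idea to hermitian forms, with ``freer'' replaced by ``larger''. Two forms $h\leq h'$ are the contraction and the restriction of a canonical coextension, and this allows us to add all inequalities as morphisms without changing the homotopy type. Since strict inequality is an open condition, the enlarged discrete category then detects the topology of a Grassmannian. The outcome is that $K^u(D)$ differs from $\GW(D)$ by exactly one copy of topological $K$-theory, and the theorems of Suslin and Karoubi finish the computation. We expect this comparison to hold for all unital $C^*$-algebras, see Conjecture \ref{conj}.

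\medskip

Section 2 sets up hermitian spaces and their coextensions. Section 3 collects the homotopy theory and the published results that we use. Section 4 proves the main result, and Section 5 treats Arakelov bundles and ends with the conjecture.

\section{The Category of Hermitian Spaces}
Throughout, $D$ is $\R$, $\C$ or $\HH$ with its standard conjugation, and vector spaces are finite-dimensional right $D$-modules. A hermitian form $h$ is determined by the real numbers $h(v)=h(v,v)$, so we treat it as a function of one variable. For a finite set $E$, the standard form on $D^E$ is denoted by $|\cdot|^2$.
\begin{de}
A hermitian space is a vector space $V$ with a non-degenerate hermitian form $h_V$. Its index is the largest dimension of a negative definite subspace. A Hilbert space is a hermitian space of index zero.
\end{de}
We write $-V$ for $(V,-h_V)$ and $\perp$ for the orthogonal sum. Every hermitian space of index $q$ is isometric to $-D^q\perp P$ for a Hilbert space $P$. Among all forms on a given vector space, the non-degenerate ones of index $q$ form an open set.

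\medskip

Forms are compared in the Loewner order: we write $h\leq h'$ if $h'-h$ is positive semidefinite, and $h<h'$ if it is positive definite. We will use the following standard estimate twice.
\begin{lem}\label{dominate}
Let $h_1,\dotsc,h_k$ be forms on $W\oplus W'$. Let $g$ be a form on $W$ with $h_i|_W<g$ for all $i$, and let $g'$ be a positive definite form on $W'$. Then $h_i<g\perp Cg'$ for all $i$ and all sufficiently large $C\in\R$.
\end{lem}
\begin{proof}
Choose a norm on $W$ and put $|w'|^2=g'(w')$. There are $a,b>0$ with
$$g(w)-h_i(w+w')\geq a|w|^2-b|w||w'|-b|w'|^2$$
for all $i$, $w$ and $w'$. After adding $C|w'|^2$ with $C>b+b^2/4a$, the right-hand side is positive definite.
\end{proof}
There are two natural choices of morphisms, and we need both.
\begin{de}
A linear map $f\colon V\to W$ of hermitian spaces is short if $h_W(fv)\leq h_V(v)$ for all $v\in V$, and it is an isometric embedding if equality always holds. We denote the category of hermitian spaces of index $q$ and short maps by $\cD_q$, and its subcategory of isometric embeddings by $\cC_q$.
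\end{de}
Isometric embeddings are injective because the forms are non-degenerate. The orthogonal complement of the image of a morphism in $\cC_q$ is a Hilbert space. Thus $\cC_q$ is an instance of Quillen's construction $\langle S,X\rangle$ from \cite{Gra76}.

\medskip

We now come to the operation that takes the place of the free coextension of a matroid. It is the familiar dilation of an operator by its defect space \cite{SNF70}.
\begin{de}
Let $f\colon V\to W$ be short, and let $\delta_f$ be the positive semidefinite form $v\mapsto h_V(v)-h_W(fv)$. Let $P_f$ be the Hilbert space obtained by dividing $(V,\delta_f)$ by its radical. The coextension of $W$ along $f$ is the hermitian space $W\times f=W\perp P_f$.
\end{de}
\begin{lem}\label{coext}
Let $f\colon V\to W$ be a morphism of $\cD_q$.
\begin{enumerate}
\item[(i)] The space $W\times f$ has index $q$, and the projection $\pr\colon W\times f\to W$ is short.
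\item[(ii)] The maps $i\colon W\to W\times f$, $w\mapsto(w,0)$, and $j\colon V\to W\times f$, $v\mapsto(fv,[v])$, are isometric embeddings with $\pr\circ\, i=\id$ and $\pr\circ\, j=f$.
\item[(iii)] Let $f'\colon V'\to W$ be short and let $g\colon V\to V'$ be an isometric embedding with $f'g=f$. Then $(w,[v])\mapsto(w,[gv])$ is an isometric embedding $W\times f\to W\times f'$. It depends functorially on $g$ and is compatible with $i$, $j$ and $\pr$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim holds because $P_f$ is positive definite. The second is the identity $h_W(fv)+\delta_f(v)=h_V(v)$. For the third, we have $\delta_{f'}(gv)=\delta_f(v)$, so $g$ induces an isometric embedding $P_f\to P_{f'}$. The compatibilities can be read off from the formulas.
\end{proof}
\begin{ex}
Let $h$ and $h'=h+|\ell|^2$ be non-degenerate forms of the same index on $V$, where $\ell$ is a non-zero linear functional. The coextension along the identity $(V,h')\to(V,h)$ is $V\oplus tD$ with the form
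$$v+ta\mapsto h(v)+|\ell(v)+a|^2.$$
Its restriction to $V$ is $h'$, and dividing by the new unit vector $t$ gives back $h$. This is the exact counterpart of the two minors of the free coextension used in \cite{Wit26}.
\end{ex}
The topology enters through the negative part of a hermitian space. From now on, $G_q$ denotes the group $\GL_q(D)$ with its Lie group topology.
\begin{de}
For a hermitian space $V$ of index $q$, we let $\Fr(V)\subset\operatorname{Hom}(D^q,V)$ be the open set of injective linear maps with negative definite image.
\end{de}
Short maps send negative vectors to negative vectors, so $\Fr$ is a functor from $\cD_q$ to $G_q$-spaces.
\begin{lem}\label{frames}
Let $V=-D^q\perp P$ for a Hilbert space $P$.
\begin{enumerate}
\item[(i)] The map $\Fr(V)\to\Fr(V)/G_q$ is a principal bundle with contractible base. Hence $\Fr$ sends every morphism of $\cD_q$ to a weak equivalence.
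\item[(ii)] The orbit of the standard frame gives a weak equivalence $U(V)/U(P)\to\Fr(V)$, where the isometry groups carry their Lie group topology.
\end{enumerate}
\end{lem}
\begin{proof}
The negative definite subspaces of dimension $q$ are the graphs of the linear maps $D^q\to P$ of operator norm less than one. These form a convex set $N$, and projecting to $D^q$ yields $\Fr(V)\cong G_q\times N$. In particular, the inclusion of any orbit is a weak equivalence, and hence so is every equivariant map between two such spaces.

Orthonormalization identifies $\Fr(V)$ with the product of the space of orthonormal negative frames and the convex set of negative definite $q\times q$ matrices. By Witt's theorem, $U(V)$ acts transitively on the first factor, and the stabilizer of the standard frame is $U(P)$.
\end{proof}

\section{Monoidal Groupoids and their K-theory}
This section fixes the spectra that we compare. All geometric realizations are taken in the homotopy invariant sense, and a functor is called a weak equivalence if it induces one on classifying spaces. Besides Quillen's Theorems A and B from \cite{Qui73}, we need two general facts.
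\begin{lem}\label{tools}
Let $\mathcal{J}$ be a small category and let $\Phi$ be a functor from $\mathcal{J}$ to spaces.
\begin{enumerate}
\item[(i)] If $\Phi$ sends all morphisms to weak equivalences and $\mathcal{I}\to\mathcal{J}$ is a weak equivalence, then $\hocolim_{\mathcal{I}}\Phi\to\hocolim_{\mathcal{J}}\Phi$ is a weak equivalence.
\item[(ii)] Suppose that $\Phi$ takes values in the poset of open subsets of a space $X$, and that the full subcategory of all $j$ with $x\in\Phi(j)$ is weakly contractible for every $x\in X$. Then $\hocolim_{\mathcal{J}}\Phi\to X$ is a weak equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), the projections to $B\mathcal{I}$ and $B\mathcal{J}$ have the values of $\Phi$ as homotopy fibers, by the lemma on quasi-fibrations in \cite[\S1]{Qui73}. Part (ii) is \cite[Theorem A.3.1]{Lur17}, in a form that goes back to McCord \cite{McC66}.
\end{proof}
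To show that a non-empty poset is weakly contractible, we will connect the inclusion of each finite subposet to a constant map by a zigzag of comparable monotone maps.

\medskip

The classifying space of a symmetric monoidal topological groupoid $\mathcal{G}$ is an $E_\infty$-space, and its group completion is a connective spectrum $K(\mathcal{G})$. Group completion is a left adjoint and preserves finite products \cite{GGN15}. It therefore commutes with geometric realizations, which are computed on underlying spaces. Monoidally isomorphic functors induce homotopic maps, and the sum of two functors induces the sum of the maps.

Each of our groupoids $\mathcal{G}$ has a discrete set of objects. Its morphisms are linear maps, and we write $\mathcal{G}$ if they carry the discrete topology and $\mathcal{G}^{\tp}$ if they carry the usual one. We put
$$R(\mathcal{G})=\operatorname{hofib}\bigl(K(\mathcal{G})\to K(\mathcal{G}^{\tp})\bigr).$$
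\begin{ex}
There are three groupoids of interest.
\begin{enumerate}
\item[(i)] The groupoid $\cV$ of vector spaces has $K(\cV)=K(D)$. The spectrum $K(\cV^{\tp})=K^{\tp}(D)$ is connective topological $K$-theory.
\item[(ii)] The groupoid $\cP$ of Hilbert spaces defines $K^u(D)=K(\cP)$. By the group completion theorem \cite{MS76}, the base point components of $\Omega^\infty K^u(D)$ and $\Omega^\infty K(D)$ have the homology of $U(D)$ and $\GL(D)$. Since compact classical groups are deformation retracts of general linear groups, we have $K(\cP^{\tp})\simeq K^{\tp}(D)$.
\item[(iii)] The groupoid $\cH$ of hermitian spaces has $K(\cH)=\GW(D)$, Karoubi's hermitian $K$-theory. We write $\GW^{\tp}(D)$ for $K(\cH^{\tp})$.
\end{enumerate}
\end{ex}
They are related by continuous symmetric monoidal functors. Let $\fgt\colon\cH\to\cV$ forget the form and let $\tau\colon\cH\to\cH$ negate it. Let $T\colon\cV\to\cV$ send $V$ to its conjugate dual $V^\dagger$ and an isomorphism to its inverse adjoint. Finally, let $\hyp\colon\cV\to\cH$ send $V$ to $V\oplus V^\dagger$ with the form $(v,\lambda)\mapsto 2\operatorname{Re}\lambda(v)$. There are natural monoidal isomorphisms
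\begin{equation}\label{relations}
T\circ\fgt\cong\fgt,\qquad \tau\circ\hyp\cong\hyp,\qquad \fgt\circ\hyp\cong\id\oplus\, T,\qquad \hyp\circ\fgt\cong\id\perp\tau.
\end{equation}
The first is given by the form and the second by $(v,\lambda)\mapsto(v,-\lambda)$. The third is the definition, and the last is inverse to $(v,w)\mapsto(v+w,\tfrac12h_V(v-w,-))$. These relations hold on the homotopy groups of the discrete, the topological and the relative theories.

\medskip

The higher Witt groups are $W_n(D)=\coker(\hyp\colon K_n(D)\to\GW_n(D))$, and $W_n^{\tp}(D)$ is defined in the same way. The following three published results are the only deep input to Section 4.
\begin{thm}[Suslin, Karoubi]\label{input}
Let $D$ be $\R$, $\C$ or $\HH$.
\begin{enumerate}
\item[(i)] The map $K(D)\to K^{\tp}(D)$ is an isomorphism on homotopy groups with $\Z/m$-coefficients for every $m\geq1$; see \cite{Sus84} and \cite[Section VI.3]{Wei13}.
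\item[(ii)] The same holds for $\GW(D)\to\GW^{\tp}(D)$; see \cite{Kar84}.
\item[(iii)] The map $W_n(D)[\tfrac12]\to W_n^{\tp}(D)[\tfrac12]$ is an isomorphism for every $n\geq0$; see \cite{Kar80a} and \cite{Kar80b}.
\end{enumerate}
\end{thm}
We will use them in the following form.
\begin{lem}\label{relative}
The groups $\pi_nR(\cV)$ are rational vector spaces, and $\fgt$ maps $\pi_nR(\cH)$ isomorphically onto the $T$-invariant subspace of $\pi_nR(\cV)$.
\end{lem}
\begin{proof}
By parts (i) and (ii) of Theorem \ref{input}, the homotopy groups of $R(\cV)$ and $R(\cH)$ are uniquely divisible. After inverting $2$, the second and fourth relations in \eqref{relations} show that the image of $\hyp$ is the $(+1)$-eigenspace of $\tau$, both in $\GW_n(D)$ and in $\GW^{\tp}_n(D)$. So the Witt groups become the $(-1)$-eigenspaces. By part (iii) and the long exact sequence of the fiber, $\tau$ acts as the identity on $\pi_nR(\cH)$.

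It follows that $\hyp\circ\fgt=2$ on $\pi_nR(\cH)$, so $\fgt$ is injective. Its image is invariant by the first relation, and an invariant element $x$ equals $\fgt(\hyp(x/2))$ by the third.
\end{proof}
It thus remains to compare $\cP$ with $\cH$, for which we use flags. Let $\cS_{q,p}$ be the groupoid of chains
$$V_0\hookrightarrow V_1\hookrightarrow\dotsb\hookrightarrow V_p$$
of morphisms in $\cC_q$ and their isomorphisms, and put $\cS_p=\coprod_q\cS_{q,p}$. Omitting and repeating entries makes $\cS_\bullet$ a simplicial symmetric monoidal groupoid under $\perp$, and likewise $\cS_\bullet^{\tp}$. Taking successive orthogonal complements gives monoidal equivalences
\begin{equation}\label{split}
\cS_p\simeq\cH\times\cP^p,\qquad V_\bullet\mapsto(V_0;P_1,\dotsc,P_p),\qquad V_i\cong V_{i-1}\perp P_i,
\end{equation}
for both topologies. Here $d_0$ replaces $V_0$ and $P_1$ by $V_0\perp P_1$, an inner face $d_i$ adds $P_i$ and $P_{i+1}$, and $d_p$ omits $P_p$. The degeneracies insert zero spaces.

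\section{Computing the K-theory of Hilbert Spaces}
Our first goal is to determine the homotopy type of the discrete category $\cC_q$. We start by using coextensions to pass to short maps.
\begin{prop}\label{short}
The inclusion $\cC_q\to\cD_q$ is a weak equivalence.
\end{prop}
\begin{proof}
Fix $W\in\cD_q$. The objects of the comma category over $W$ are the short maps $f\colon V\to W$, and its morphisms are the isometric embeddings over $W$. By Lemma \ref{coext}, sending $f$ to $\pr\colon W\times f\to W$ is an endofunctor of this category. The maps $j$ form a natural transformation to it from the identity, and the maps $i$ form one from the constant functor with value $\id_W$. Hence the comma category is contractible, and Theorem A applies.
\end{proof}
Next we introduce coordinates. Let $\cL_q$ be the poset of pairs $(E,h)$, where $E$ is a finite set of positive integers and $h$ is a non-degenerate form of index $q$ on $D^E$. The order is
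$$(E,h)\preceq(E',h')\quad\text{if}\quad E\subset E'\ \text{ and }\ h'|_{D^E}\leq h.$$
In this situation the inclusion $D^E\to D^{E'}$ is short, so we obtain a functor $\cL_q\to\cD_q$.
\begin{prop}\label{coordinates}
The functor $\cL_q\to\cD_q$ is a weak equivalence.
\end{prop}
\begin{proof}
The comma category over $W$ is the non-empty poset of triples $(E,h,f)$ with $f\colon(D^E,h)\to W$ short. Here $(E,h,f)\preceq(E',h',f')$ means that $(E,h)\preceq(E',h')$ and that $f'$ extends $f$.

Fix a finite subposet. Choose $\varepsilon>0$ such that $h_\varepsilon=h+\varepsilon|\cdot|^2$ is non-degenerate of index $q$ for each of its members. Choose a set $E_0$ of $\dim W$ positive integers that is disjoint from all the sets $E$ that occur, and identify $W$ with $D^{E_0}$. For a member $(E,h,f)$, define a form on $D^E\oplus W$ by
$$\widetilde h(v+w)=h_W(fv+w)+\bigl(h_\varepsilon(v)-h_W(fv)\bigr).$$
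The term in parentheses is a positive definite form in $v$. So $(v,w)\mapsto(fv+w,v)$ identifies $\widetilde h$ with the coextension of $W$ along $f\colon(D^E,h_\varepsilon)\to W$. In particular, $\widetilde h$ is non-degenerate of index $q$ and $f+\id_W$ is short. Moreover, $\widetilde h$ restricts to $h_\varepsilon$ on $D^E$ and to $h_W$ on $W$. We thus have
$$(E,h,f)\ \succeq\ (E,h_\varepsilon,f)\ \preceq\ (E\cup E_0,\widetilde h,f+\id_W)\ \succeq\ (E_0,h_W,\id_W).$$
The formulas show that all four terms are monotone in $(E,h,f)$, and the last one is constant. So the comma category is weakly contractible, and Theorem A applies.
\end{proof}
The advantage of $\cL_q$ is that its spaces of frames form an open cover of a Stiefel manifold.
\begin{prop}\label{contractible}
The space $\hocolim_{\cC_q}\Fr$ is weakly contractible.
\end{prop}
\begin{proof}
By the two previous propositions, Lemma \ref{frames} (i) and Lemma \ref{tools} (i), we may replace $\cC_q$ by $\cL_q$. For $n\geq q$, let $\cL_{q,n}$ be the subposet where $E\subset\{1,\dotsc,n\}$, and let $\cL'_{q,n}$ be the subposet where $E=\{1,\dotsc,n\}$.

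We first check that $\cL'_{q,n}\to\cL_{q,n}$ is a weak equivalence. The comma category under $(E,h)$ consists of the non-degenerate forms $h'$ of index $q$ on $D^n$ with $h'|_{D^E}\leq h$. For every $C>0$, it contains the form $h\perp C|\cdot|^2$, where the second summand lives on the coordinates outside $E$. Given finitely many elements $h'$, choose $\varepsilon>0$ such that all the forms $h'-\varepsilon|\cdot|^2$ are still non-degenerate of index $q$. Their restrictions to $D^E$ are strictly smaller than $h$. For large $C$, Lemma \ref{dominate} therefore gives the zigzag
$$h'\ \preceq\ h'-\varepsilon|\cdot|^2\ \succeq\ h\perp C|\cdot|^2$$
in the comma category. So Theorem A applies, and by Lemma \ref{tools} (i) the homotopy colimits of $\Fr$ over $\cL'_{q,n}$ and $\cL_{q,n}$ agree.

On $\cL'_{q,n}$, the functor $\Fr$ takes values in the open subsets of the space $\St_q(D^n)$ of injective linear maps $D^q\to D^n$. Fix such a map, let $W$ be its image, and let $W'$ be the orthogonal complement of $W$ for the standard form. Consider the subposet of those $h\in\cL'_{q,n}$ that are negative definite on $W$. It contains the forms $-\varepsilon|\cdot|^2\perp C|\cdot|^2$ on $W\oplus W'$. By Lemma \ref{dominate}, any finitely many of its elements are dominated by such a form, if we choose first $\varepsilon$ small and then $C$ large. The subposet is hence cofiltered and so weakly contractible. Now Lemma \ref{tools} (ii) yields
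$$\hocolim_{\cL_{q,n}}\Fr\ \simeq\ \hocolim_{\cL'_{q,n}}\Fr\ \simeq\ \St_q(D^n).$$
This space is $(n-q-1)$-connected. As $\cL_q$ is the increasing union of the $\cL_{q,n}$, the claim follows.
\end{proof}
We can now see that the topology on the groupoids of flags makes no difference.
\begin{thm}\label{flags}
The maps $B\cC_q\to|B\cS_{q,\bullet}|\to|B\cS^{\tp}_{q,\bullet}|$ are weak equivalences, and all three spaces are weakly equivalent to $BG_q$.
\end{thm}
\begin{proof}
The first map includes the objects of the groupoids $\cS_{q,p}$. It is a weak equivalence by the swallowing lemma \cite[Lemma 1.6.5]{Wal85}, so it suffices to treat the composite.

Let $Y_p$ be the homotopy colimit of the continuous functor $V_\bullet\mapsto\Fr(V_0)$ on $\cS^{\tp}_{q,p}$. Explicitly, it is the disjoint union, over the isomorphism classes of chains, of the Borel constructions for the automorphism group of $V_\bullet$ acting on $\Fr(V_0)$. The $Y_p$ form a simplicial $G_q$-space, where $d_0$ uses the map $\Fr(V_0)\to\Fr(V_1)$. Including objects gives a $G_q$-equivariant map
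$$\hocolim_{\cC_q}\Fr\longrightarrow|Y_\bullet|.$$
The homotopy orbits $\Fr(V)_{hG_q}$ are contractible by Lemma \ref{frames} (i). Passing to homotopy orbits therefore turns this map into $B\cC_q\to|B\cS_{q,\bullet}^{\tp}|$. Its source is weakly contractible by Proposition \ref{contractible}, so we are done once we show the same for $|Y_\bullet|$.

Send a chain $Q_\bullet$ of Hilbert spaces to the chain $-D^q\perp Q_\bullet$ with its standard frame. This defines a simplicial map $B\cS_{0,\bullet}^{\tp}\to Y_\bullet$ which is bijective on components in each degree. By \eqref{split}, the automorphism group of $-D^q\perp Q_\bullet$ is $U(-D^q\perp Q_0)\times\prod_iU(P_i)$, while that of $Q_\bullet$ is $U(Q_0)\times\prod_iU(P_i)$. So the map is a weak equivalence in each degree by Lemma \ref{frames} (ii). Finally, $|B\cS^{\tp}_{0,\bullet}|$ is contractible, because placing the zero space in front of a chain is an extra degeneracy.
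\end{proof}
For $D=\R$ and $q=1$, this says that $B\cC_1\simeq B\Z/2\Z$, which is a stable counterpart of the theorem of B\"okstedt, Brun and Dupont \cite{BBD98}. In general the answer is not aspherical. For example, $B\cC_1\simeq\C P^\infty$ for $D=\C$.
\begin{thm}\label{comparison}
The inclusion $\cP\to\cH$ induces an equivalence $R(\cP)\simeq R(\cH)$. In other words, the square
\begin{center}
\begin{tikzcd}
K^u(D)\arrow[r]\arrow[d] & \GW(D)\arrow[d]\\
K^{\tp}(D)\arrow[r] & \GW^{\tp}(D)
\end{tikzcd}
\end{center}
is homotopy cartesian.
\end{thm}
\begin{proof}
By Theorem \ref{flags}, the map of $E_\infty$-spaces $|B\cS_\bullet|\to|B\cS_\bullet^{\tp}|$ is a weak equivalence. Group completion commutes with geometric realization, and so do homotopy fibers of maps of spectra. Hence $|R(\cS_\bullet)|\simeq0$. The spectra $R(\cS_p)$ are uniformly bounded below, so the geometric realization spectral sequence
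$$E^1_{p,n}=\pi_nR(\cS_p)\Rightarrow\pi_{p+n}|R(\cS_\bullet)|$$
converges to zero. By \eqref{split}, we have $E^1_{p,n}\cong\pi_nR(\cH)\oplus\pi_nR(\cP)^{\oplus p}$. For $p\geq2$, this group is generated by degenerate elements. The normalized complex is thus concentrated in degrees $1$ and $0$, where it is the map
$$\pi_nR(\cP)\longrightarrow\pi_nR(\cH)$$
induced by the inclusion. So $E^2_{1,n}$ is the kernel of this map, $E^2_{0,n}$ is its cokernel, and all other columns vanish. There is no room for further differentials, which forces both groups to be zero.
\end{proof}
All the pieces of the main result are now in place. Recall that $K_n(D)^+=\ker(1-T)$ and $K_n(D)^-=\im(1-T)$.
\begin{thm}\label{main}
The groups $K_n(D)^-$ are rational vector spaces, and there is an equivalence
$$K^u(D)\vee\bigvee_{n\geq1}\Sigma^nH\bigl(K_n(D)^-\bigr)\simeq K(D)$$
which is the forgetful map on the first summand. It identifies $K_n^u(D)$ with $K_n(D)^+$ for all $n\geq0$.
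\end{thm}
\begin{proof}
By Theorem \ref{comparison} and Lemma \ref{relative}, the spectrum $R(\cV)$ is rational and $\pi_*R(\cP)$ maps isomorphically onto the $(+1)$-eigenspace of $T$ in $\pi_*R(\cV)$. A rational spectrum is a wedge of Eilenberg--MacLane spectra. So there is such a wedge $R^-$ with a map $R^-\to R(\cV)$ which realizes the inclusion of the $(-1)$-eigenspace, and $R(\cP)\vee R^-\to R(\cV)$ is an equivalence.

The fiber sequences
$$R(\cP)\to K^u(D)\to K^{\tp}(D)\qquad\text{and}\qquad R(\cV)\to K(D)\to K^{\tp}(D)$$
have the same base. Hence the cofiber of $K^u(D)\to K(D)$ agrees with that of $R(\cP)\to R(\cV)$, and $R^-$ maps to it by an equivalence. This shows that $K^u(D)\vee R^-\to K(D)$ is an equivalence.

In the resulting decomposition $K_n(D)=K_n^u(D)\oplus\pi_nR^-$, the involution $T$ is the identity on the first summand by \eqref{relations}, and it is $-1$ on the second. The second summand is uniquely divisible, so $\ker(1-T)=K^u_n(D)$ and $\im(1-T)=\pi_nR^-$. Finally, $T$ is the identity on $K_0(D)=\Z$, so $\pi_nR^-=0$ for $n\leq0$.
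\end{proof}
Let us translate this back into group homology.
\begin{cor}\label{homology}
The map $H_*(U(D);\Z)\to H_*(\GL(D);\Z)$ is split injective, and $H_*(U(D);\Q)$ is the free graded-commutative algebra on $\bigoplus_{n\geq1}K_n(D)^+\otimes\Q$. For $i<n$, this describes $H_i(U_n(D);\Q)$, and the map $H_i(U_n(D);\Z)\to H_i(\GL_n(D);\Z)$ is split injective.
\end{cor}
\begin{proof}
By Theorem \ref{main}, the base point component of $\Omega^\infty K^u(D)$ is a retract of that of $\Omega^\infty K(D)$, which gives the first claim. The rational homology of a connected infinite loop space is the free graded-commutative algebra on its rational homotopy groups, which gives the second. For $i<n$, the map $H_i(U_n(D);\Z)\to H_i(U(D);\Z)$ is an isomorphism by Sah's stability theorem \cite{Sah86}. Its composite with the map to $H_i(\GL(D);\Z)$ factors through $H_i(\GL_n(D);\Z)$.
\end{proof}
\begin{rem}\label{low}
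In degree one, the theorem is the polar decomposition $D^\times=U_1(D)\times\R_{>0}$ for $D=\R$ and $D=\C$. In degree two, we have $T\{a,b\}=\{\bar a^{-1},\bar b^{-1}\}=\{\bar a,\bar b\}$ on Steinberg symbols. Therefore $K_2^u(\R)=K_2(\R)$, and $K_2^u(\C)$ is the subgroup of $K_2(\C)$ fixed by complex conjugation, in agreement with \cite{Sah86}. Parts (i) and (ii) of Theorem \ref{input} are needed only for the integral statement: the identification $K_n^u(D)[\frac12]\cong K_n(D)^+[\frac12]$ uses just Theorem \ref{comparison} and part (iii).
\end{rem}

\section{Computing the K-theory of Arakelov Bundles}
Let $F$ be a number field and put $A=F\otimes_\Q\R=\prod_{v\mid\infty}F_v$. A metric on a finitely generated free $A$-module is a positive definite hermitian form on each of its factors. An Arakelov bundle is a finitely generated projective $\cO_F$-module $M$ together with a metric on $M_A=M\otimes_\Z\R$. A sequence of Arakelov bundles is exact if the underlying sequence of modules is exact and the outer terms carry the induced metric and the quotient metric.

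\medskip

We describe their $K$-theory with the $Q$-construction, which agrees with the $S_\bullet$-construction used in \cite{DK19} by the argument of \cite[Section 1.9]{Wal85}. Let $\cA$ and $\cB$ be the exact categories of finitely generated projective $\cO_F$-modules and of finitely generated free $A$-modules. For $M\in\cB$, we put $M_A=M$. A morphism $P'\to P$ in $Q\cB$ identifies $P'$ with a subquotient $P_2/P_1$ of $P$. A metric on $P$ induces one on $P'$ through $P_2/P_1\cong P_2\cap P_1^\perp$, and this is compatible with composition.
\begin{de}
Let $\cE$ be $\cA$ or $\cB$, and let $P\in\cB$. The category $Z_\cE(P)$ has as objects the pairs $(M,h)$ with $M\in\cE$ and $h$ a metric on $M_A\oplus P$. A morphism $(M,h)\to(M',h')$ is a morphism $M\to M'$ in $Q\cE$ for which $h$ is the metric induced by $h'$.
\end{de}
Then $Z_\cA(0)$ is the $Q$-construction of Arakelov bundles, and we define
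$$K_n(\overline{\cO}_F)=\pi_{n+1}BZ_\cA(0).$$
Passing to induced metrics makes $Z_\cE$ a contravariant functor on $Q\cB$. The next lemma once more compares the restriction and the contraction of a new element, now in combination with Whitehead's lemma on elementary matrices.
\begin{lem}\label{invariance}
The functor $Z_\cE$ sends every morphism of $Q\cB$ to a weak equivalence.
\end{lem}
\begin{proof}
Exact sequences in $\cB$ split. So every morphism of $Q\cB$ is a composite of isomorphisms and of the two morphisms $P\to P\oplus At$ which exhibit $P$ as a submodule and as a quotient. These induce the restriction and the contraction
$$r_t,\,c_t\colon Z_\cE(P\oplus At)\to Z_\cE(P).$$
Let $\mathbf 1\in\cE$ be the free module of rank one. Regarding $At$ as $\mathbf 1_A$ gives a third functor $(M,h)\mapsto(M\oplus\mathbf1,h)$. The two morphisms $M\to M\oplus\mathbf 1$ of $Q\cE$ yield natural transformations to it from $r_t$ and from $c_t$. Hence $r_t\simeq c_t$, and it suffices to treat $r_t$.

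Let $s_t\colon Z_\cE(P)\to Z_\cE(P\oplus At)$ adjoin $t$ as an orthogonal unit vector. Then $r_ts_t=\id$. For the other composite, we add a second element $u$ and consider the homotopic functors
$$r_u,\,c_u\colon Z_\cE(P\oplus At\oplus Au)\to Z_\cE(P\oplus At).$$
An element $g\in\mathrm{SL}_2(\Z)$ acts on $At\oplus Au$, and pulling back metrics gives an automorphism $g^*$ of their source. If $g$ fixes $t$ and sends $u$ to $u\pm t$, then $r_ug^*=r_u$. If $g$ fixes $u$ and sends $t$ to $t\pm u$, then $c_ug^*=c_u$ and so $r_ug^*\simeq r_u$. Every element of $\mathrm{SL}_2(\Z)$ is a product of these matrices, so $r_ug^*\simeq r_u$ for all $g$. For the rotation $g$ with $t\mapsto u$ and $u\mapsto-t$, we have $r_ug^*s_u=s_tr_t$. Therefore
$$s_tr_t=r_ug^*s_u\simeq r_us_u=\id,$$
as required.
\end{proof}
This shows that the $K$-theory of Arakelov bundles is glued from its finite and its infinite part.
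\begin{thm}\label{gluing}
The square
\begin{center}
\begin{tikzcd}
BZ_\cA(0)\arrow[r]\arrow[d] & BZ_\cB(0)\arrow[d]\\
BQ\cA\arrow[r] & BQ\cB
\end{tikzcd}
\end{center}
given by $M\mapsto M_A$ and by forgetting the metric is homotopy cartesian.
\end{thm}
\begin{proof}
Let $Z$ be the category of triples $(M,P,h)$ with $M\in Q\cA$, $P\in Q\cB$ and $h$ a metric on $M_A\oplus P$, with morphisms defined as before. It is fibered over $Q\cB$ with fibers $Z_\cA(P)$, and it is fibered over $Q\cA$ with fibers $Z_\cB(M_A)$. For both choices of $\cE$, consider the diagram
\begin{center}
\begin{tikzcd}
Z_\cE(0)\arrow[r]\arrow[d] & Z\arrow[r]\arrow[d] & Z_\cB(0)\arrow[d]\\
Q\cE\arrow[r] & Q\cA\times Q\cB\arrow[r] & Q\cB
\end{tikzcd}
\end{center}
in which the left maps put $0$ in the other variable and the right maps send $(M,P)$ to $M_A\oplus P$. By Lemma \ref{invariance} and Theorem B, the left square is homotopy cartesian in both cases. For $\cE=\cB$, the horizontal composites are the identity. Since the three categories in the lower row are connected, comparing vertical homotopy fibers shows that the right square is homotopy cartesian. For $\cE=\cA$, the outer square is the one in the statement.
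\end{proof}
The right-hand side of this square was computed in Section 4. We write $K_n(A)^-=\bigoplus_{v\mid\infty}K_n(F_v)^-$.
\begin{thm}\label{arakelov}
There is a long exact sequence
$$\dotsb\to K_{n+1}(\cO_F)\to K_{n+1}(A)^-\to K_n(\overline{\cO}_F)\to K_n(\cO_F)\to K_n(A)^-\to\dotsb$$
which ends with the surjection $K_0(\overline{\cO}_F)\to K_0(\cO_F)$. For $n\geq1$, we have
$$K_n(\overline{\cO}_F)\cong K_n(\cO_F)_{\mathrm{tors}}\oplus\coker\bigl(K_{n+1}(\cO_F)\to K_{n+1}(A)^-\bigr).$$
\end{thm}
\begin{proof}
A flag of free $A$-modules with a metric splits canonically into the orthogonal sum of its successive quotients. Their $S_\bullet$-construction is therefore the bar construction for $\perp$. By the ``$+=Q$'' theorem \cite{Gra76}, $BQ\cB$ is likewise the bar construction for $\oplus$. So $BZ_\cB(0)\to BQ\cB$ induces the identity of $\Z$ on $\pi_1$, and the forgetful map
$$\bigoplus_{v\mid\infty}K_n^u(F_v)\longrightarrow\bigoplus_{v\mid\infty}K_n(F_v)$$
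on $\pi_{n+1}$ for $n\geq1$. By Theorem \ref{main}, this map is injective with cokernel $K_n(A)^-$. Its homotopy fiber is thus connected and has $\pi_n\cong K_n(A)^-$. Now Theorem \ref{gluing} gives the long exact sequence.

Let $n\geq1$. The kernel of $K_n(\cO_F)\to K_n(A)^-$ contains the torsion subgroup, because the target is a rational vector space. Conversely, every element of $K_n(\cO_F)$ of infinite order is detected by a regulator $K_n(A)\to\R$ given by a stable class in the continuous cohomology of the groups $\GL_N(A)$. This is Dirichlet's unit theorem for $n=1$ and Borel's theorem \cite{Bor74}, \cite{Bor77} for $n\geq2$. The continuous real cohomology of a compact group vanishes in positive degrees. So these regulators vanish on $\bigoplus_vK_n^u(F_v)$ and factor through $K_n(A)^-$. Hence the kernel is exactly the torsion subgroup, and $K_n(\overline{\cO}_F)$ is an extension of $K_n(\cO_F)_{\mathrm{tors}}$ by the stated cokernel. This cokernel is divisible, so the extension splits.
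\end{proof}
\begin{rem}
For $n=0$, we get an extension of $K_0(\cO_F)$ by the quotient of $\bigoplus_{v\mid\infty}\R$ by the logarithms of units. This is the familiar description of the arithmetic Grothendieck group \cite{GS90}. In higher degrees, the sequence has the same shape as the one for the higher arithmetic $K$-groups proposed by Deligne \cite{Del87} and constructed by Takeda \cite{Tak05}, with $K_{n+1}(A)^-$ in place of the real vector space in which the regulator takes values. For $F=\Q$, Remark \ref{low} gives $K_2(\R)^-=0$, so that $K_1(\overline{\Z})\cong\Z/2\Z$.
\end{rem}
We end with the generalization announced in the introduction. The statement of Theorem \ref{comparison} makes sense for any unital $C^*$-algebra, using hermitian forms on finitely generated projective modules. Our proof does not carry over as it stands, since the module $P_f$ need not be projective. It is projective when $\delta_f$ is invertible, and this suggests the following.
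\begin{conj}\label{conj}
For every unital real or complex $C^*$-algebra, the inclusion of positive definite forms into all non-degenerate hermitian forms on finitely generated projective modules induces an equivalence $R(\cP)\simeq R(\cH)$.
\end{conj}
Theorem \ref{comparison} proves this for $\R$, $\C$ and $\HH$.

\begin{thebibliography}{GGN15}

\bibitem[BBD98]{BBD98} M.~B\"okstedt, M.~Brun and J.~Dupont. Homology of $O(n)$ and $O^1(1,n)$ made discrete: an application of edgewise subdivision. \emph{J. Pure Appl. Algebra} 123 (1998), 131--152.

\bibitem[Bor74]{Bor74} A.~Borel. Stable real cohomology of arithmetic groups. \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235--272.

\bibitem[Bor77]{Bor77} A.~Borel. Cohomologie de $\mathrm{SL}_n$ et valeurs de fonctions z\^eta aux points entiers. \emph{Ann. Scuola Norm. Sup. Pisa} 4 (1977), 613--636.

\bibitem[Del87]{Del87} P.~Deligne. Le d\'eterminant de la cohomologie. \emph{Contemp. Math.} 67 (1987), 93--177.

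\bibitem[DK19]{DK19} T.~Dyckerhoff and M.~Kapranov. \emph{Higher Segal Spaces}. Lecture Notes in Math. 2244, Springer, 2019.

\bibitem[DPS88]{DPS88} J.~Dupont, W.~Parry and C.-H.~Sah. Homology of classical Lie groups made discrete, II. \emph{J. Algebra} 113 (1988), 215--260.

\bibitem[Dup01]{Dup01} J.~Dupont. \emph{Scissors Congruences, Group Homology and Characteristic Classes}. World Scientific, 2001.

\bibitem[GGN15]{GGN15} D.~Gepner, M.~Groth and T.~Nikolaus. Universality of multiplicative infinite loop space machines. \emph{Algebr. Geom. Topol.} 15 (2015), 3107--3153.

\bibitem[Gra76]{Gra76} D.~Grayson. Higher algebraic $K$-theory II (after Daniel Quillen). In Lecture Notes in Math. 551, Springer, 1976, 217--240.

\bibitem[GS90]{GS90} H.~Gillet and C.~Soul\'e. Characteristic classes for algebraic vector bundles with Hermitian metric, I, II. \emph{Ann. of Math.} 131 (1990), 163--238.

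\bibitem[Kar80a]{Kar80a} M.~Karoubi. Th\'eorie de Quillen et homologie du groupe orthogonal. \emph{Ann. of Math.} 112 (1980), 207--257.

\bibitem[Kar80b]{Kar80b} M.~Karoubi. Le th\'eor\`eme fondamental de la $K$-th\'eorie hermitienne. \emph{Ann. of Math.} 112 (1980), 259--282.

\bibitem[Kar84]{Kar84} M.~Karoubi. Relations between algebraic $K$-theory and Hermitian $K$-theory. \emph{J. Pure Appl. Algebra} 34 (1984), 259--263.

\bibitem[Lur17]{Lur17} J.~Lurie. \emph{Higher Algebra}. 2017.

\bibitem[McC66]{McC66} M.~McCord. Singular homology groups and homotopy groups of finite topological spaces. \emph{Duke Math. J.} 33 (1966), 465--474.

\bibitem[Mil83]{Mil83} J.~Milnor. On the homology of Lie groups made discrete. \emph{Comment. Math. Helv.} 58 (1983), 72--85.

\bibitem[MS76]{MS76} D.~McDuff and G.~Segal. Homology fibrations and the ``group-completion'' theorem. \emph{Invent. Math.} 31 (1976), 279--284.

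\bibitem[Qui73]{Qui73} D.~Quillen. Higher algebraic $K$-theory I. In Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem[Sah86]{Sah86} C.-H.~Sah. Homology of classical Lie groups made discrete, I. Stability theorems and Schur multipliers. \emph{Comment. Math. Helv.} 61 (1986), 308--347.

\bibitem[Sah89]{Sah89} C.-H.~Sah. Homology of classical Lie groups made discrete, III. \emph{J. Pure Appl. Algebra} 56 (1989), 269--312.

\bibitem[SNF70]{SNF70} B.~Sz.-Nagy and C.~Foia\c{s}. \emph{Harmonic Analysis of Operators on Hilbert Space}. North-Holland, 1970.

\bibitem[Sus84]{Sus84} A.~Suslin. On the $K$-theory of local fields. \emph{J. Pure Appl. Algebra} 34 (1984), 301--318.

\bibitem[Tak05]{Tak05} Y.~Takeda. Higher arithmetic $K$-theory. \emph{Publ. Res. Inst. Math. Sci.} 41 (2005), 599--681.

\bibitem[Wal85]{Wal85} F.~Waldhausen. Algebraic $K$-theory of spaces. In Lecture Notes in Math. 1126, Springer, 1985, 318--419.

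\bibitem[Wei13]{Wei13} C.~Weibel. \emph{The $K$-book}. Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\bibitem[Wit26]{Wit26} T.~Wittich. $K_1$ of matroids. arXiv:2610.15551, 2026.

\end{thebibliography}

\end{document}
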